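\documentclass[11pt]{article}

\usepackage{fullpage,latexsym,amsmath,amssymb}

\newcommand{\braced}[1]{{\left\{#1\right\}}}
\newcommand{\suchthat}{{\,:\,}}
\newcommand{\load}{\mathit{load}}
\newcommand{\hatc}{{\hat c}}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}

\newcommand{\Qed}{\hspace*{1ex}\hfill\rule{1ex}{1ex}}
\newenvironment{Proof}{\paragraph*{Proof}}{\Qed\medskip}

\title{Reconstructing Nested Polyatomic Structures:\\
Proof of the Latin Tableau Conjecture and of\\
the Wide Partition Conjecture for Free Matroids}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
A polyatomic structure is a matrix whose cells are empty or hold one of
several types of atoms. Reconstructing it from the row and column sums of
each type is NP-hard as soon as there are two types. We consider {\em
nested\/} instances, in which the number of types is arbitrary and type $a$
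must occur exactly once in each of the first $\lambda_a$ rows and columns,
and nowhere else.

The Wide Partition Conjecture for free matroids, due to Chow and Taylor and
published in 2003, predicts that such an instance has a solution whenever
every set of types, merged into a single type, satisfies the Gale--Ryser
condition. It is the free case of a generalization of Rota's basis
conjecture, and it was known for at most three distinct values $\lambda_a$.
The stronger Latin Tableau Conjecture predicts for which symbol frequencies a
Young diagram can be filled with no symbol repeated in a row or a column.

We prove both conjectures. They follow from a necessary and sufficient
condition for packing matchings of prescribed sizes into a matrix of
capacities that is non-increasing along rows and columns. The proof is
elementary and yields a polynomial-time reconstruction algorithm.
\end{abstract}

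%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\section{Introduction}

High-resolution electron microscopy makes it possible to count the atoms of a
crystal along lattice lines. Recovering the crystal from such counts, called
{\em discrete X-rays}, is one of the basic tasks of discrete tomography. For
a planar crystal with $t$ types of atoms, observed along the two axes, an
instance specifies for each type $a$ the number $r^a_x$ of its atoms in row
$x$ and the number $s^a_y$ of its atoms in column $y$. A {\em realization\/}
is a matrix that has these sums and holds at most one atom in each cell. An
instance with a realization is {\em consistent}.

For $t=1$, the theorem of Gale and Ryser \cite{Gale57,Ryser57} characterizes
consistency by a short list of inequalities. For larger $t$ the problem is
hard. Its NP-completeness was established for six types by Gardner, Gritzmann
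and Prangenberg \cite{GaGrPr00}, for three by Chrobak and D\"urr
\cite{ChrDur01}, and for two by D\"urr, Gu\'{\i}\~nez and Matamala
\cite{DuGuMa12}. A Gale--Ryser theorem for many types can therefore be
expected only for structured sums. There is a natural candidate for the
condition. Choose any set of types, add up their sums, and require the
resulting one-type instance to be consistent. We call this the {\em
color-blind test}. It is necessary, but in general not sufficient.

This paper concerns a class of instances for which the test has long been
conjectured to suffice. In a {\em unit instance\/} all sums are 0 or 1, so
type $a$ has to match a given set of $\lambda_a$ rows with a given set of
$\lambda_a$ columns. We number the types so that
$\lambda=(\lambda_1\ge\dots\ge\lambda_t)$ is a partition, and call it the
partition of {\em totals}. The instance is {\em nested\/} if both sets equal
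$\braced{1,\dots,\lambda_a}$ for each $a$.

The conjecture was first stated in the language of tableaux. We identify
$\lambda$ with its Young diagram $\braced{(x,y)\suchthat y\le\lambda_x}$ and
write $\lambda'$ for the conjugate partition. A {\em Latin tableau\/} of
shape $\lambda$ is a filling of the diagram with no symbol repeated in a row
or a column. The partition $\lambda$ is {\em Latin\/} if it has such a
filling in which every row $x$ holds the symbols $1,\dots,\lambda_x$. It is
{\em wide\/} if every partition $\nu$ formed by some of its rows satisfies
\[
   \nu_1+\dots+\nu_q \;\ge\; \nu'_1+\dots+\nu'_q \qquad\mbox{for all } q.
\]
The {\em Wide Partition Conjecture for free matroids}, formulated by Chow and
Taylor and published by Chow, Fan, Goemans and Vondr\'ak \cite{ChFaGoVo03},
asserts that a partition is Latin if and only if it is wide. It is the free
case of a conjecture on matroids that was designed as an inductive approach
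to Rota's basis conjecture \cite{HuaRot94}. D\"urr and Gu\'{\i}\~nez
\cite{DurGui13,Guinez14} observed that it is a statement about X-rays:
$\lambda$ is Latin when the nested instance is consistent, and wide when this
instance passes the color-blind test. See Figure~\ref{fig: example}.

\begin{figure}[htb]
\[
\begin{array}{c|cccc}
A & 4 & 1 & 2 & 3\\
B & 3 & 2 & 4 & 1\\
C & 2 & 3 & 1 &  \\
D & 1 &   &   &
\end{array}
\hspace{2.5cm}
\begin{array}{|cccc|}
\hline
D & C & B & A\\
A & B & C & \cdot\\
C & A & \cdot & B\\
B & \cdot & A & \cdot\\
\hline
\end{array}
\]
\caption{\em\small A tableau showing that $\lambda=(4,4,3,1)$ is Latin, and
the corresponding realization of the nested instance. Each row of the tableau
lists the columns occupied by one type of atom.}
\label{fig: example}
\end{figure}

The authors of \cite{ChFaGoVo03} also raised a more general question, now
called the {\em Latin Tableau Conjecture\/} \cite{ChoTie24}. The {\em type\/}
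of a Latin tableau is the partition $\mu$ that lists the frequencies of its
symbols. Let $\alpha_q(\lambda)$ be the largest number of cells of $\lambda$
that can be filled using $q$ symbols, with no repetition in a row or a
column. The conjecture says that, for partitions $\lambda$ and $\mu$ of the
same integer, a Latin tableau of shape $\lambda$ and type $\mu$ exists if and
only if $\mu_1+\dots+\mu_q\le\alpha_q(\lambda)$ for all $q$. This is an
instance of the problem of Folkman and Fulkerson \cite{FolFul69} on edge
colorings of bipartite graphs with color classes of given sizes. The
analogous statement is false already for skew diagrams
\cite{ChFaGoVo03,ChoTie24}.

Only special cases of the two conjectures have appeared. Wide partitions were
shown to be Latin when they have two distinct part sizes \cite{ChFaGoVo03},
and later, by Allsop, Kotlar and Wanless \cite{AlKoWa25}, when they have
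three. Aharoni, Berger, Guo and Kotlar \cite{AhBeGuKo23} proved a weaker dual
statement about covers, and further families of shapes are treated in
\cite{Daugherty26}. Chow and Tiefenbruck \cite{ChoTie24} showed that the
bounds $\alpha_1,\dots,\alpha_4$ can always be attained simultaneously, and
checked the Latin Tableau Conjecture for all shapes inside a $12\times12$
square.

We prove both conjectures in full (Theorems~\ref{thm: latin tableau}
and~\ref{thm: wide}). In particular, the color-blind test decides nested
instances with any number of types, and a realization can be constructed in
polynomial time. We do not prove the conjecture for general matroids, nor
Rota's conjecture.

The proof goes through a more general problem. A {\em cell\/} is a pair
$(x,y)$ of positive integers, and a {\em matching\/} is a finite set of
cells, no two in the same row or column. A {\em capacity function\/} $c$
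assigns to each cell a nonnegative integer or $\infty$. It is {\em
monotone\/} if $c(x,y)\ge c(x+1,y)$ and $c(x,y)\ge c(x,y+1)$ for all cells.
\begin{quote}
\begin{description}
\samepage
\item[Monotone Packing Problem]~
  \begin{description}
  \item[Instance:] a monotone capacity function $c$ with a finite total,
        and positive integers $\mu_1,\dots,\mu_t$;
  \item[Query:] Are there matchings $M_1,\dots,M_t$ with $|M_a|=\mu_a$, such
        that each cell $p$ lies in at most $c(p)$ of them?
  \end{description}
\end{description}
\end{quote}
Our main result, Theorem~\ref{thm: packing}, is that the answer is positive
if and only if
\begin{equation}\label{eqn: condition}
  \sum_{a=1}^t \max(\mu_a-k-l,\,0) \;\le\; \sum_{x>k}\,\sum_{y>l} c(x,y)
  \qquad\mbox{for all } k,l\ge0 .
\end{equation}

Section~\ref{sec: idea} outlines the argument. Section~\ref{sec: packings}
collects the elementary facts about packings. The main new tool, the Exchange
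Lemma, is proved in Section~\ref{sec: exchange}, and in
Section~\ref{sec: mirrors} we use it to bring packings into a normal form.
Section~\ref{sec: proof} contains the proofs of the three theorems. Some
consequences and limits of the result are discussed in
Section~\ref{sec: final}.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\section{The General Idea of the Proof}\label{sec: idea}

Removing one matching from a Young diagram does not usually leave a Young
diagram, which makes induction on the matchings awkward. We keep all the
matchings throughout the proof, and change the capacities instead.

The {\em level\/} of a cell $(x,y)$ is $x+y$. The $m$ cells of level $m+1$
form an antidiagonal that we call, borrowing a term from \cite{ChrDur01}, the
{\em mirror of order $m$}. Suppose that we give infinite capacity to the
mirror and to all cells above it. For large $m$ the problem becomes trivial,
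since all matchings fit on the mirror. For $m=0$ it is the original problem.
We move the mirror towards the top-left corner, one level at a time, and
repair the packing after each move. The intermediate capacities are all
monotone. This is why we need general monotone capacities, even though the
conjectures involve only the values 0 and 1.

A repair step has to lower the capacity of a cell $p=(k+1,l+1)$ lying just
below the mirror of order $m=k+l$. This cell is the tip of the region $x>k$,
$y>l$ that appears in (\ref{eqn: condition}). If each matching used as few
cells of this region as its size allows, then (\ref{eqn: condition}) would
guarantee spare capacity somewhere in the region, and a standard alternating
chain would carry it to $p$.

The obstacle is a matching that contains a cell $(x,y)$ with $x\le k$ and
$y\le l$. Such a cell uses up one of the first $k$ rows and one of the first
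$l$ columns at once, and so it forces an extra cell into the region. We show
that cells above the mirror can always be eliminated. Let $(x,y')$ and
$(x',y)$ be the mirror cells in the row and in the column of $(x,y)$. We
could try to move the offending cell to $(x',y)$ by a chain of swaps between
rows $x$ and $x'$, or to $(x,y')$ by a chain of swaps between columns $y$ and
$y'$. Either chain may end by pushing another matching into $(x,y)$. The main
idea is to use a single chain that passes from the two rows to the two
columns, or back, whenever it meets a matching that contains one of the two
mirror cells. This chain never returns to $(x,y)$. It may move one other cell
above the mirror, but a weight function shows that we still make progress.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\section{Packings with Given Sizes and Capacities}\label{sec: packings}

We fix the sizes $\mu_1,\dots,\mu_t$, and write $z^+=\max(z,0)$. For
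matchings $M_1,\dots,M_t$, the {\em load\/} of a cell $p$ is the number
$\load(p)$ of indices $a$ with $p\in M_a$. The matchings form a {\em
$c$-packing\/} if $|M_a|=\mu_a$ for all $a$ and $\load(p)\le c(p)$ for all
$p$. A cell is {\em full\/} if $\load(p)=c(p)$, so a cell of infinite
capacity is never full. For a set of cells $S$, we write $c(S)$ and
$\load(S)$ for the sums over $S$.

\paragraph*{The structure function.}
For $k,l\ge0$, define the {\em corner\/}
$S_{kl}=\braced{(x,y)\suchthat x>k,\ y>l}$ and the {\em structure function\/}
\[
   \tau_{kl} \;=\; c(S_{kl})-\sum_{a=1}^t(\mu_a-k-l)^+ .
\]
Condition (\ref{eqn: condition}) says that $\tau_{kl}\ge0$ for all $k,l$. Its
necessity follows from the next lemma, which is the corner constraint of
\cite{ChoTie24}.

\begin{lemma}\label{lem: corner}
Every matching $M$ satisfies $|M\cap S_{kl}|\ge|M|-k-l$. Equality holds if
$M$ meets each of the first $k$ rows and each of the first $l$ columns, and
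has no cell $(x,y)$ with $x\le k$ and $y\le l$.
\end{lemma}

\begin{Proof}
The cells outside $S_{kl}$ are covered by $k$ rows and $l$ columns, and each
of these lines contains at most one cell of $M$. Under the additional
assumptions each line contains exactly one, and these $k+l$ cells are
distinct.
\end{Proof}

\paragraph*{Swaps.}
To {\em swap rows $x$ and $x'$\/} in a matching $M$ means to move its cell in
row $x$, if any, to row $x'$, and its cell in row $x'$, if any, to row $x$,
without changing their columns. The result is a matching of the same size.
Column swaps are defined in the same way.

Given matchings $M_1,\dots,M_t$ and rows $x<x'$, the {\em swap graph\/} is a
directed multigraph whose vertices are the columns and one extra vertex
$\ast$. Each $M_a$ contributes one arc. It leads from the column of the cell
of $M_a$ in row $x$ to the column of its cell in row $x'$, where $\ast$
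stands for a missing cell. A column $z$ has out-degree $\load(x,z)$ and
in-degree $\load(x',z)$. Swapping the two rows in $M_a$ reverses its arc.

The following lemma is an application of the classical alternating-chain
argument for edge colorings.

\begin{lemma}\label{lem: vacancy}
Let $c$ be monotone, $x\le x'$ and $y\le y'$. If $(x',y')$ is not full in
some $c$-packing, then $(x,y)$ is not full in some $c$-packing.
\end{lemma}

\begin{Proof}
We can pass through the cell $(x,y')$, so by symmetry it is enough to treat
the case $y=y'$, $x<x'$. Take a packing in which $(x',y)$ is not full. We may
assume that $(x,y)$ is full, so that
\[
   \load(x,y)=c(x,y)\ge c(x',y)>\load(x',y).
\]
Thus $y$ has more outgoing than incoming arcs in the swap graph. Starting at
$y$, follow unused arcs until we reach $\ast$ or cannot continue. This trail
ends at a vertex $z\ne y$, and if $z$ is a column then
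$\load(x',z)>\load(x,z)$.

Swap the two rows in all matchings on the trail. One unit of load moves from
$(x,y)$ to $(x',y)$, where there is room for it. If $z$ is a column, one unit
also moves from $(x',z)$ to $(x,z)$. There is room for it as well, because
before the swaps $\load(x,z)<\load(x',z)\le c(x',z)\le c(x,z)$. No other load
changes.
\end{Proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\section{The Exchange Lemma}\label{sec: exchange}

In this section $c$ is monotone, and we fix two rows $x<x'$ and two columns
$y<y'$. These four lines intersect in the set
$Q=\braced{x,x'}\times\braced{y,y'}$. We call row $x$ and column $y$ the {\em
near lines}, and row $x'$ and column $y'$ the {\em far lines}.

\paragraph*{Pairs.}
The cells of the four lines that lie outside $Q$ split into {\em pairs\/}:
\[
   \braced{(x,z),(x',z)} \ \mbox{ for } z\ne y,y',
   \qquad\qquad
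   \braced{(v,y),(v,y')} \ \mbox{ for } v\ne x,x'.
\]
Each pair has a {\em near cell}, listed first, and a {\em far cell}. By
monotonicity, the capacity of the near cell is at least that of the far cell.

\paragraph*{Slots and links.}
Consider a $c$-packing. A matching $M_a$ has a {\em slot\/} in each of the
four lines that contains no cell of $M_a\cap Q$. The slot is {\em near\/} or
{\em far\/} according to its line. If $M_a$ has a cell in this line, the slot
is {\em located\/} at the pair containing that cell. Otherwise it is located
at $\ast$. The number of near slots at a pair is the load of its near cell,
and the number of far slots is the load of its far cell.

We group the slots of each $M_a$ into {\em links\/} of two slots, as follows.
\[
\begin{array}{l@{\qquad}l@{\qquad}l}
M_a\cap Q & \mbox{links} & \mbox{kind}\\ \hline
\emptyset & \braced{\mbox{row }x,\ \mbox{row }x'} \mbox{ and }
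            \braced{\mbox{column }y,\ \mbox{column }y'} & \mbox{both mixed}\\
\braced{(x,y')}  & \braced{\mbox{row }x',\ \mbox{column }y}  & \mbox{mixed}\\
\braced{(x',y)}  & \braced{\mbox{row }x,\ \mbox{column }y'}  & \mbox{mixed}\\
\braced{(x',y')} & \braced{\mbox{row }x,\ \mbox{column }y}   & \mbox{near}\\
\braced{(x,y)}   & \braced{\mbox{row }x',\ \mbox{column }y'} & \mbox{far}\\
\mbox{two cells} & \mbox{none} &
\end{array}
\]
A mixed link has one near and one far slot, a near link has two near slots,
and a far link has two far slots.

To {\em flip\/} a slot located at a pair means to move the corresponding cell
of $M_a$ to the other cell of the pair. Flipping a slot located at $\ast$
moves no cell. The following flips can be carried out by swapping rows $x,x'$
or columns $y,y'$ in $M_a$, so they leave $M_a$ a matching of size $\mu_a$.
\begin{description}
\item[(F1)] {\em Both slots of a mixed link.} If $M_a\cap Q=\emptyset$, swap
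the two lines of the link. The other link of $M_a$ is not affected and can be
flipped independently, and $M_a$ remains disjoint from $Q$. Otherwise, swap
both the rows and the columns. Within $Q$, this replaces $(x,y')$ by
$(x',y)$, or conversely.
\item[(F2)] {\em Either one slot of a near link.} Swap the rows to flip the
row slot, or the columns to flip the column slot. Within $Q$, this replaces
$(x',y')$ by $(x,y')$ or $(x',y)$.
\item[(F3)] {\em The row slot of a far link.} Swap the rows. Within $Q$, this
replaces $(x,y)$ by $(x',y)$.
\end{description}

\begin{lemma}[Exchange Lemma]\label{lem: exchange}
Let $c$ be monotone, with $c(x,y')=c(x',y)=\infty$. Any $c$-packing with
$\load(x,y)>0$ can be transformed into a $c$-packing in such a way that
\begin{description}
\item{\rm (a)} the load of $(x,y)$ decreases by one, and the load of
$(x',y')$ does not increase;
\item{\rm (b)} outside $Q$, either no load changes, or the only change is
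that one unit of load moves from the far cell of some pair to its near cell.
\end{description}
\end{lemma}

Figure~\ref{fig: exchange} shows an example with $x=y=1$ and $x'=y'=2$.
Swapping the rows in matching $A$ frees $(1,1)$, but moves $A$ into the full
cell $(1,3)$. That cell belongs to $B$, which also contains $(2,1)$. Swapping
only the rows in $B$ would put $B$ into $(1,1)$. So we swap the columns too,
and the chain ends in the empty cell $(4,1)$.

\begin{figure}[htb]
\[
\begin{array}{cc|c}
A & \cdot & B\\
B & \cdot & A\\ \hline
\cdot & A & \\
\cdot & B &
\end{array}
\qquad\longrightarrow\qquad
\begin{array}{cc|c}
\cdot & B & A\\
A & \cdot & B\\ \hline
\cdot & A & \\
B & \cdot &
\end{array}
\]
\caption{\em\small An exchange. The top-left block is $Q$, and the six cells
shown outside $Q$ have capacity $1$.}
\label{fig: exchange}
\end{figure}

\begin{Proof}
Let $M_a$ contain $(x,y)$. If it also contains $(x',y')$, swap the two rows
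in $M_a$, and we are done. Otherwise $M_a$ has a far link. Let $f_0$ be its
row slot.

We construct a sequence $f_0,n_1,f_1,n_2,\dots$ of distinct slots, in which
the $f_i$ are far and the $n_i$ are near. The packing is not modified during
the construction. Suppose that the sequence has been built up to $f_i$.
\begin{enumerate}
\item If $f_i$ is located at $\ast$, or at a pair whose near cell is not
full, stop.
\item Otherwise, let $n_{i+1}$ be a near slot, not chosen before, located at
the same pair as $f_i$.
\item If $n_{i+1}$ belongs to a near link, stop. Otherwise it belongs to a
mixed link, and we let $f_{i+1}$ be the far slot of this link.
\end{enumerate}
The slots $f_1,f_2,\dots$ are distinct, since they are linked to distinct
near slots. They differ from $f_0$, whose link is not mixed.

We must check that Step~2 is possible. Let $p$ and $p'$ be the near and the
far cell of the pair in question, and suppose that $j$ of the slots
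$f_0,\dots,f_i$ are located at this pair. Exactly $j-1$ of its near slots
have been chosen so far. Since $p$ is full,
\[
   j\;\le\;\load(p')\;\le\;c(p')\;\le\;c(p)\;=\;\load(p),
\]
so another near slot is available. There are finitely many slots, and thus
the construction stops.

Now flip all slots in the sequence. We use (F3) for $f_0$, then (F1) for each
link $\braced{n_i,f_i}$, and (F2) for the last slot if we stopped in Step~3.
All these links are different, so we obtain matchings of the same sizes.

Within $Q$, flip (F3) removes one unit of load from $(x,y)$, and no flip adds
load to $(x,y)$ or to $(x',y')$. This gives (a). The other two cells of $Q$
have infinite capacity.

Outside $Q$, the slots $f_i$ and $n_{i+1}$ are located at the same pair and
move their cells in opposite directions, so together they change no load. A
load can therefore change only if we stopped in Step~1 at a pair. In that
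case one unit moves from its far cell to its near cell, which was not full.
This gives (b) and shows that the result is a $c$-packing.
\end{Proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\section{Mirrors and Normal Packings}\label{sec: mirrors}

Fix an integer $m\ge0$. A cell is {\em inner\/} if its level is at most $m$,
a {\em mirror cell\/} if its level is $m+1$, and {\em outer\/} otherwise. A
capacity function is {\em $m$-relaxed\/} if it is monotone and is infinite on
all inner and mirror cells.

\paragraph*{Weights.}
The {\em weight\/} of a cell is
\[
 w(x,y)\;=\;\left\{\begin{array}{ll}
   m+2-x-y & \mbox{if $(x,y)$ is inner,}\\
   0       & \mbox{if $(x,y)$ is a mirror cell,}\\
   1       & \mbox{if $(x,y)$ is outer,}
 \end{array}\right.
\]
and the weight of a packing is $\sum_p w(p)\,\load(p)$. See
Figure~\ref{fig: weights}.

\begin{figure}[htb]
\[
\begin{array}{cc|cccc}
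4 & 3 & 2 & {\bf 0} & 1 & 1\\
3 & 2 & {\bf 0} & 1 & 1 & 1\\ \hline
2 & {\bf 0} & 1 & 1 & 1 & 1\\
{\bf 0} & 1 & 1 & 1 & 1 & 1\\
1 & 1 & 1 & 1 & 1 & 1
\end{array}
\]
\caption{\em\small The weights for $m=4$, with the mirror in bold. The
bottom-right block is part of the corner $S_{22}$.}
\label{fig: weights}
\end{figure}

\paragraph*{Normal packings.}
We call a packing {\em normal\/} if
\begin{description}
\item[(N1)] no matching contains an inner cell, and
\item[(N2)] every matching that contains an outer cell meets each of the
first $m$ rows and each of the first $m$ columns.
\end{description}

\begin{lemma}\label{lem: normal}
Let $c$ be $m$-relaxed. Any $c$-packing that is not normal can be transformed
into a $c$-packing of smaller weight.
\end{lemma}

\begin{Proof}
Suppose first that (N1) fails, and let $(x,y)$ be an inner cell with positive
load. Put
\[
   g=m+1-x-y\ge1,\qquad x'=x+g,\qquad y'=y+g .
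\]
Then $(x,y')$ and $(x',y)$ are mirror cells, so Lemma~\ref{lem: exchange}
applies. These two cells have weight 0, and $w(x,y)=g+1$. By part (a) of that
lemma, the weight contributed by $Q$ drops by at least $g+1$. By part (b), it
remains to show that
\begin{equation}\label{eqn: pair}
   w(p)-w(p')\;\le\;g
\end{equation}
for every pair with near cell $p$ and far cell $p'$.

The level of $p'$ exceeds that of $p$ by $g$. Moreover, $p'$ is not a mirror
cell, because the only mirror cells in row $x'$ and column $y'$ belong to
$Q$. If $p'$ is inner, then so is $p$, and $w(p)-w(p')=g$. If $p'$ is outer,
then $p$ has level at least $m+2-g$, and hence $w(p)\le g$. This proves
(\ref{eqn: pair}).

Suppose now that (N1) holds and (N2) fails. By symmetry, we can assume that
some $M_a$ contains an outer cell and misses a row $x\le m$. Let $y=m+1-x$,
so that $(x,y)$ is a mirror cell. If $M_a$ has a cell in column $y$, then
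this cell is neither inner nor equal to $(x,y)$. It is therefore outer, and
we replace it by $(x,y)$. If $M_a$ has no cell in column $y$, we replace any
one of its outer cells by $(x,y)$. In both cases $M_a$ remains a matching of
the same size. The capacity of $(x,y)$ is infinite, and the weight drops by
one.
\end{Proof}

\begin{corollary}\label{cor: tight}
Let $c$ be $m$-relaxed. If there is a $c$-packing, then there is one in which
\[
   \load(S_{kl})\;=\;\sum_{a=1}^t(\mu_a-m)^+
   \qquad\mbox{whenever } k+l=m .
\]
\end{corollary}

\begin{Proof}
Weights are nonnegative integers, so repeated use of Lemma~\ref{lem: normal}
yields a normal packing. Let $k+l=m$. All cells of $S_{kl}$ are outer, and
all cells $(x,y)$ with $x\le k$ and $y\le l$ are inner. If $M_a$ has no outer
cell, it lies on the mirror, so $\mu_a\le m$ and $M_a\cap S_{kl}=\emptyset$.
Otherwise, by (N1) and (N2), equality holds in Lemma~\ref{lem: corner}, and
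$|M_a\cap S_{kl}|=\mu_a-m$. In both cases $|M_a\cap S_{kl}|=(\mu_a-m)^+$.
\end{Proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\section{The Proof of the Conjectures}\label{sec: proof}

We first solve the Monotone Packing Problem by retracting the mirror. The two
conjectures then follow by taking $c$ to be the indicator function of a Young
diagram.

\subsection{Retracting the Mirror}

Let $c$ be a monotone capacity function with a finite total, and let
$\tau_{kl}$ be its structure function. For $m\ge0$ define
\[
  c_m(x,y)\;=\;\left\{\begin{array}{ll}
     \infty & \mbox{if } x+y\le m+1,\\
     c(x,y) & \mbox{if } x+y\ge m+2.
  \end{array}\right.
\]
Every cell has level at least 2, so $c_0=c$.

\begin{lemma}\label{lem: retraction}
Suppose that $\tau_{kl}\ge0$ whenever $k+l=m$. If there is a
$c_{m+1}$-packing, then there is a $c_m$-packing.
\end{lemma}

\begin{Proof}
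Call a capacity function $\hatc$ {\em intermediate\/} if it agrees with $c_m$
outside level $m+2$, and satisfies $c(p)\le\hatc(p)<\infty$ on level $m+2$.
Such a function is monotone. Indeed, let $p'$ be the right or the lower
neighbor of a cell $p$. Either $\hatc(p)=\infty$, or $p'$ has level at least
$m+3$ and $\hatc(p')=c(p')\le c(p)\le\hatc(p)$. Thus $\hatc$ is $m$-relaxed.

The given $c_{m+1}$-packing is a $\hatc$-packing for the intermediate
function $\hatc(p)=\max(c_m(p),\load(p))$. We show that if an intermediate
function $\hatc\ne c_m$ has a packing, then one of its values can be lowered
by one so that it remains intermediate and still has a packing. After
finitely many such steps we reach $c_m$.

Choose a cell $p=(k+1,l+1)$ of level $m+2$ with $\hatc(p)>c(p)$. Then
$k+l=m$. Take the $\hatc$-packing given by Corollary~\ref{cor: tight}. Since
$\tau_{kl}\ge0$, we have
\[
   \load(S_{kl})\;=\;\sum_{a=1}^t(\mu_a-m)^+\;\le\;c(S_{kl})
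   \;<\;\hatc(S_{kl}).
\]
So some cell of $S_{kl}$ is not full with respect to $\hatc$. By
Lemma~\ref{lem: vacancy}, there is a $\hatc$-packing in which $p$ is not
full. It remains a packing when $\hatc(p)$ is lowered by one.
\end{Proof}

\begin{theorem}\label{thm: packing}
Let $c$ be a monotone capacity function with a finite total. A $c$-packing of
matchings of sizes $\mu_1,\dots,\mu_t$ exists if and only if
{\rm (\ref{eqn: condition})} holds. If it exists, it can be found in time
polynomial in $N=\mu_1+\dots+\mu_t$ and the size of the table of nonzero
capacities.
\end{theorem}

\begin{Proof}
\begin{description}
\item[$(\Rightarrow)$] By Lemma~\ref{lem: corner}, any packing satisfies
$\sum_a(\mu_a-k-l)^+\le\load(S_{kl})\le c(S_{kl})$.
\item[$(\Leftarrow)$] Let $n=\max_a\mu_a$. Placing each matching on the
mirror of order $n$ gives a $c_n$-packing. Applying
Lemma~\ref{lem: retraction} for $m=n-1,\dots,0$, we obtain a $c$-packing.
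\end{description}
All steps are constructive. There are at most $N$ values of $m$. For each of
them a capacity is lowered at most $N$ times, because the initial excess of
$\hatc$ over $c_m$ is at most the total load. A packing has weight at most
$N^2$, so each lowering needs at most $N^2$ applications of
Lemma~\ref{lem: normal}, one search for a cell that is not full, and one
application of Lemma~\ref{lem: vacancy}. Every chain involved has length
$O(t)$.
\end{Proof}

\subsection{Latin Tableaux}

\begin{theorem}[Latin Tableau Conjecture]\label{thm: latin tableau}
Let $\lambda$ and $\mu$ be partitions of the same integer. A Latin tableau of
shape $\lambda$ and type $\mu$ exists if and only if
$\mu_1+\dots+\mu_q\le\alpha_q(\lambda)$ for all $q$.
\end{theorem}

\begin{Proof}
Necessity follows from the definition of $\alpha_q$. For sufficiency, let $c$
be 1 on the diagram of $\lambda$ and 0 elsewhere. This function is monotone.
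Fix $k,l\ge0$, and let $q$ be the number of parts of $\mu$ that exceed $k+l$.
A union of $q$ matchings has at most $q(k+l)$ cells outside $S_{kl}$, so
$\alpha_q(\lambda)\le q(k+l)+c(S_{kl})$. Therefore
\[
  \sum_a(\mu_a-k-l)^+ \;=\;\mu_1+\dots+\mu_q-q(k+l)
  \;\le\;\alpha_q(\lambda)-q(k+l)\;\le\;c(S_{kl}).
\]
Theorem~\ref{thm: packing} gives disjoint matchings $M_a$ of sizes $\mu_a$
inside the diagram. Their total size is that of $\lambda$, so they cover it.
Write the symbol $a$ in the cells of $M_a$.
\end{Proof}

The differences $\delta_q=\alpha_q(\lambda)-\alpha_{q-1}(\lambda)$ are
non-increasing \cite[Lemma~2.1]{deWerra71}, so we may take $\mu=\delta$. Thus
every Young diagram has a single Latin tableau in which, for all $q$ at once,
the first $q$ symbols fill $\alpha_q(\lambda)$ cells. This is the form in
which the question was asked in \cite{ChFaGoVo03}.

\subsection{Wide Partitions and Polyatomic Structures}

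We describe a unit instance by the sets $R_a$ and $C_a$ of rows and columns
in which type $a$ has sum 1. A realization is a family of disjoint matchings
$M_a$ with these row and column sets. The next lemma says that the nested
instance is the hardest one with given totals. The case in which only the
sets on one side are arbitrary was derived in \cite{ChFaGoVo03} from Galvin's
theorem \cite{Galvin95}.

\begin{lemma}\label{lem: compression}
If the nested instance with totals $\lambda$ is consistent, then so is every
unit instance with totals $\lambda$.
\end{lemma}

\begin{Proof}
We use induction on the sum of all elements of all the sets $R_a$ and $C_a$.
If the instance is not nested, we can assume by symmetry that there are rows
$x<x'$ for which $D=\braced{a\suchthat x\notin R_a,\ x'\in R_a}$ is not
empty. Replace $x'$ by $x$ in $R_a$ for every $a\in D$. By induction, the new
instance has a realization. In it, every matching that meets row $x'$ also
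meets row $x$.

Consider the swap graph for rows $x$ and $x'$, ignoring matchings that miss
both rows. No arc leaves $\ast$, and each column has in-degree and out-degree
at most one. For $a\in D$ the arc of $M_a$ enters $\ast$. Extend it backwards
to a maximal path. The paths obtained for different $a\in D$ have only $\ast$
in common. In every column on these paths, exchange the contents of the cells
in rows $x$ and $x'$. This swaps the two rows in exactly the matchings on the
paths, and keeps all matchings disjoint. The matchings $M_a$ with $a\in D$
now meet row $x'$ instead of row $x$. The other matchings on the paths meet
both rows, so their row sets do not change. We have obtained a realization of
the original instance.
\end{Proof}

\begin{theorem}[Wide Partition Conjecture for free matroids]\label{thm: wide}
For every partition $\lambda$ the following conditions are equivalent:
\begin{description}
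\item{\rm (a)} $\lambda$ is wide;
\item{\rm (b)} $\lambda$ is Latin;
\item{\rm (c)} the nested instance with totals $\lambda$ is consistent;
\item{\rm (d)} every unit instance with totals $\lambda$ is consistent;
\item{\rm (e)} the nested instance with totals $\lambda$ passes the
color-blind test.
\end{description}
These conditions can be tested, and the realizations in {\rm (c)} and
{\rm (d)} constructed, in time polynomial in the number of types and the
dimensions of the matrix.
\end{theorem}

\begin{Proof}
\begin{description}
\item[(a)$\,\Rightarrow\,$(b)] Let $c$ be the indicator function of
$\lambda$, and let $\mu=\lambda'$. Fix $k,l\ge0$ and put
$\nu=(\lambda_{k+1},\lambda_{k+2},\dots)$. We have
\[
  c(S_{kl})=\sum_{x>k}\lambda_x-\sum_{x>k}\min(\lambda_x,l)
  \qquad\mbox{and}\qquad
  \sum_j(\lambda'_j-k-l)^+=\sum_{x>k+l}\lambda_x .
\]
Subtracting, we get
\begin{equation}\label{eqn: wide}
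  \tau_{kl}\;=\;(\nu_1+\dots+\nu_l)-(\nu'_1+\dots+\nu'_l),
\end{equation}
which is nonnegative since $\lambda$ is wide. By Theorem~\ref{thm: packing},
there is a Latin tableau of shape $\lambda$ in which each symbol $j$ occurs
$\lambda'_j$ times. For any $q$, the symbols $1,\dots,q$ fill
$\lambda'_1+\dots+\lambda'_q=\sum_x\min(\lambda_x,q)$ cells. At most
$\min(\lambda_x,q)$ of them are in row $x$, so this bound is attained in
every row. Taking $q=\lambda_x$ shows that row $x$ holds the symbols
$1,\dots,\lambda_x$.

\item[(b)$\,\Rightarrow\,$(c)] If the tableau has symbol $y$ in row $a$ and
column $j$, put an atom of type $a$ in cell $(j,y)$. Type $a$ then occurs
once in each of the first $\lambda_a$ rows and columns. No cell gets two
atoms, because no column of the tableau repeats a symbol.

\item[(c)$\,\Rightarrow\,$(d)] This is Lemma~\ref{lem: compression}.

\item[(d)$\,\Rightarrow\,$(e)] The nested instance is a unit instance, and
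every consistent instance passes the test.

\item[(e)$\,\Rightarrow\,$(a)] Merging a set of types whose totals form the
partition $\nu$ gives row sums $\nu'$ and column sums $\nu'$. In a 0-1 matrix
with these sums, column $y$ has at most $\min(\nu'_y,q)$ ones in the first
$q$ rows. Hence
$\nu'_1+\dots+\nu'_q\le\sum_y\min(\nu'_y,q)=\nu_1+\dots+\nu_q$.
\end{description}
The proof shows that the conditions hold if and only if the numbers
(\ref{eqn: wide}) are nonnegative, and it is enough to check this for
$k+l<t$. The realizations are produced by Theorem~\ref{thm: packing} and by
polynomially many steps of the induction in Lemma~\ref{lem: compression}.
\end{Proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\section{Final Comments}\label{sec: final}

We have shown that the necessary conditions proposed in \cite{ChFaGoVo03} are
sufficient, both for Latin partitions and for Latin tableaux of a given type.

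\paragraph*{Consequences for arbitrary sums.}
Theorem~\ref{thm: wide} also gives a sufficient condition for general
instances. Suppose that the row sums and the column sums of type $a$ both add
up to $N_a>0$, and that the largest of these sums is $\Delta_a$. Split $N_a$
into $\Delta_a$ parts that differ by at most one, and let $\lambda$ consist
of the parts obtained from all types. {\em If $\lambda$ is wide, the instance
is consistent.} To see this, take for each $a$ a bipartite multigraph whose
degrees are the sums of type $a$. By K\"onig's theorem it is a union of
$\Delta_a$ matchings, and exchanges along alternating paths make their sizes
differ by at most one. The row and column sets of all these matchings form a
unit instance with totals $\lambda$. Realize it by
Theorem~\ref{thm: wide}(d), and merge the matchings that belong to each type.

If each type $a$ has sum $\Delta_a$ in the first $N_a/\Delta_a$ rows and
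columns, the condition is also necessary. In that case K\"onig's theorem
splits any realization into a realization of the nested instance.

\paragraph*{Relation to multicommodity flows.}
Consider a complete bipartite network with capacity $c(x,y)$ on the arc from
row $x$ to column $y$. Commodity $a$ must send $\mu_a$ units from the rows to
the columns, with at most one of its units at any vertex. For general
capacities, cut conditions do not guarantee an integral flow, even when $c$
is the indicator function of a skew diagram \cite{ChFaGoVo03,ChoTie24}.
Theorem~\ref{thm: packing} shows that for monotone capacities they do, for
any number of commodities, and that only the cuts $S_{kl}$ have to be
checked.

\paragraph*{General matroids.}
The full Wide Partition Conjecture \cite{ChFaGoVo03} asks for more. Given a
wide partition $\lambda$ and independent sets of sizes
$\lambda_1,\lambda_2,\dots$ in any matroid, it should be possible to write
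these sets in the rows of the diagram so that all columns are independent.
For square shapes this is Rota's basis conjecture.
Theorem~\ref{thm: wide}(d) settles the case in which independence means that
the elements are distinct. Our chains move a symbol from one row of the
tableau to another, which has no evident meaning when the rows are unrelated
independent sets. Is there a version of the Exchange Lemma for a wider class
of matroids?

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\end{document}
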